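# The geometric P=W conjecture for generic character varieties of every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson for all $GL_n$-character varieties with generic semisimple local monodromy, in every rank and genus. This includes the twisted character varieties of closed curves. Following Daskalopoulos, Dostoglou and Wentworth, we rescale equivariant harmonic maps and pass to the limit. This extends the Hitchin map to the Berkovich analytification of the character variety. We show that every fibre of the extension is contractible, including those over singular and non-reduced spectral curves.

## 1. Introduction

### 1.1. The conjecture

Let $X$ be a compact Riemann surface of genus $g_X$, let $P\subset X$ be finite and nonempty, and put $U=X\setminus P$. For $p\in P$ fix a semisimple conjugacy class $C_p\subset GL_n(\mathbb C)$. Let $m=(m_{p,\alpha})$ be the multiplicities of the eigenvalues. We assume that the classes are **generic**: $\prod_p\det C_p=1$, and for $0<r<n$ no product obtained by choosing $r$ eigenvalues of each $C_p$ equals $1$.

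Let $R$ be the variety of representations of $\pi_1(U)$ with these local monodromies, and let $M=R/PGL_n$. If nonempty, $M$ is smooth, connected and affine, of dimension
$$d=n^2(2g_X-2+|P|)-\sum m_{p,\alpha}^2+2,$$
and $R\to M$ is a principal bundle [HLR]. We assume $M\neq\emptyset$ and $d>0$. One puncture with a primitive $n$-th root of unity as monodromy gives the twisted character variety of the closed curve.

Choose real weights $\beta=(\beta_{p,\alpha})$ with $\sum m_{p,\alpha}\beta_{p,\alpha}=0$. The usual choice is $\beta=0$. Tame nonabelian Hodge theory [Si1, BB] equips each $\rho\in M(\mathbb C)$ with a harmonic metric. It identifies $M(\mathbb C)$ homeomorphically with a smooth quasi-projective moduli space $M_{\rm Dol}$ of stable parabolic Higgs bundles.

We normalize the Higgs field $\varphi$ so that the flat connection is $\nabla-\frac12(\varphi+\varphi^*)$, with $\nabla$ unitary. Its graded residues are semisimple, with eigenvalues $\xi_{p,\alpha}$ independent of $\rho$, and $\operatorname{Re}\xi_{p,\alpha}=\beta_{p,\alpha}$. The characteristic polynomial of $\varphi$ defines the Hitchin map
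$$h_\beta:M(\mathbb C)\cong M_{\rm Dol}\longrightarrow \mathbb A_n:=\bigoplus_{j=1}^nH^0\big(X,\Omega_X(P)^{\otimes j}\big),$$
which is a proper morphism on $M_{\rm Dol}$ [Y]. We view elements of $\mathbb A_n$ as monic polynomials. Write $t\cdot a=(t^ja_j)$ and $\|a\|=\max_j\|a_j\|^{1/j}$.

Choose a smooth projective compactification $\overline M$ with simple normal crossing boundary $\bigcup D_i$, such that all nonempty intersections of the $D_i$ are connected. Their nerve is the **dual boundary complex** $\mathbb D$. A partition of unity subordinate to small neighbourhoods of the $D_i$ gives a map $\mathrm{ev}$ from a neighbourhood of infinity in $M(\mathbb C)$ to $\mathbb D$, well defined up to homotopy.

The geometric P=W conjecture ([KNPS, Conjecture 1.1]; in this setting [Si2, Conjecture 11.1] and [Su]) predicts that a homotopy equivalence identifies $\mathbb D$ with the sphere at infinity of the Hitchin base, and $\mathrm{ev}$ with the Hitchin map.

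### 1.2. Previous results

The full conjecture was known in these cases:

- the Painlevé spaces (Szabó [Sz], Némethi–Szabó [NS]) and the rank three $\widetilde E_6$ surface (Eper–Szabó; see [HS, §1]);
- rank one, and closed curves of genus one (Mauri–Mazzon–Stevenson [MMS]);
- the untwisted rank two varieties of closed curves (Huang–Su [HS]).

The weaker statement $\mathbb D\simeq S^{d-1}$ was proved by Simpson [Si2] in rank two on punctured spheres. Su [Su] proved it in every rank when some $C_p$ has $n$ distinct eigenvalues. To my knowledge, even this weaker statement was open for twisted varieties with $n\ge3$ and $g_X\ge2$.

### 1.3. New results

Let $A$ be the asymptotic cone of $h_\beta(M)$, that is, the set of limits of $\varepsilon_i\cdot h_\beta(\rho_i)$ with $\varepsilon_i\to0^+$.

**Theorem A.** *Let $M$ be any generic character variety as above.*

1. *The cone $A$ is independent of $\beta$. It is equivariantly isomorphic to $\mathbb C^{d/2}$ with positive weights, and there is an equivariant polynomial retraction $\pi:\mathbb A_n\to A$. In particular $S=(A\setminus0)/\mathbb R_{>0}$ is a $(d-1)$-sphere.*
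2. *There is a homotopy equivalence $\kappa:\mathbb D\to S$ such that, for every $\beta$, the maps $\kappa\circ\mathrm{ev}$ and $[\pi\circ h_\beta]$ are homotopic outside a compact subset of $M(\mathbb C)$.*

The map $[\pi\circ h_\beta]$ is the Hitchin map at infinity. If $\beta=0$ and all eigenvalues have modulus one, as in the twisted case, then $h_\beta(M)$ is a cone. So it equals $A$, and $\pi\circ h_\beta=h_\beta$. Whenever $h_\beta(M)$ is an affine subspace, $\pi$ maps it isomorphically onto $A$ (see the end of §2).

Theorem A follows from a stronger statement. Let $M^{\rm an}$ be the Berkovich analytification of $M$ over trivially valued $\mathbb C$. The hybrid space
$$M^{\rm hyb}=M^{\rm an}\sqcup\big(M(\mathbb C)\times(0,1]\big)$$
is a space of multiplicative seminorms on $\mathbb C[M]$, with the topology of pointwise convergence. Here $(\rho,\varepsilon)$ stands for $f\mapsto|f(\rho)|^\varepsilon$. Closed sets on which a set of generators of $\mathbb C[M]$ is bounded are compact. The Archimedean part is dense [J, Theorem C].

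**Theorem B.** *The map $(\rho,\varepsilon)\mapsto\varepsilon\cdot h_\beta(\rho)$ extends to a continuous proper map $H_\beta:M^{\rm hyb}\to\mathbb A_n$. Its restriction $H$ to $M^{\rm an}$ is independent of $\beta$ and has image $A$. Every fibre of $H:M^{\rm an}\to A$ is contractible.*

We do not treat singular character varieties, so the theorem of [HS] is not a special case of ours.

### 1.4. Method and credit

Daskalopoulos, Dostoglou and Wentworth [DDW1] showed that rescaled equivariant harmonic maps to $\mathbb H^3$ converge to a harmonic map to a tree, and that this tree realizes the valuative limit of the representations. We use this idea with the building of norms in place of the tree.

In rank two the resulting boundary map appears in [DDW2] and is used in [HS]; see also [CH]. Ultralimits in higher rank are due to Parreau [Pa]. The use of non-critical paths to find apartments comes from [KNPS]. The asymptotics in §4 are a variant of results of Mochizuki [Mo] and Sagman–Smillie [SS]. A correspondence between valuations and points of the Hitchin base was anticipated in [KS, KNPS].

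The main new steps are in §§5–6. A spectral curve determines a single finite cell decomposition of $X$, such that every limiting harmonic map with that spectral curve sends each cell into one apartment. The gluing data between cells form a scheme over a valuation ring. The maximum principle shows that this scheme is smooth, and good reduction gives contractibility.

## 2. The Hitchin base

In this section $\beta$ is **general**. This means that the $\beta_{p,\alpha}$ are distinct for each $p$, and that $\sum m'_{p,\alpha}\beta_{p,\alpha}\ne0$ for every integer vector $0\le m'\le m$ not proportional to $m$. These conditions remove finitely many proper subspaces from the space of weights.

**Proposition 2.1.** *For general $\beta$, the map $h_\beta$ has connected fibres. Its image is $\{b^j:b\in B_0\}$, for some $j\mid n$ and some affine subspace $B_0\subset\mathbb A_{n/j}$ of dimension $d/2$. If $d>2$, then $j=1$.*

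*Proof.* We use the spectral correspondence as in [DDP]. Blow up the total space of $\Omega_X(P)$ at the points $(p,\xi_{p,\alpha})$, and remove the strict transforms of the fibres over $P$. The resulting surface $Q$ is affine over $X$ and has trivial canonical bundle. Near $p$ it is obtained by adjoining the function $z^{-1}\prod_\alpha(y-\xi_{p,\alpha})$, where $z$ is a coordinate at $p$ and $y$ is the fibre coordinate.

Since the $\xi_{p,\alpha}$ are distinct, the residue of $\varphi$ is semisimple and determines the parabolic flag. Our Higgs bundles are therefore the stable pure one-dimensional sheaves on $Q$, of a fixed Euler characteristic, whose support cycle is compact and has *type* $m$. The type of a cycle is its vector of intersection numbers with the exceptional curves.

Compact effective divisors of type $m'$ correspond to monic polynomials with multiplicity at least $m'_{p,\alpha}$ at each $(p,\xi_{p,\alpha})$. These form an affine space $B(m')$. By the residue theorem and the choice of $\beta$, each component of a divisor of type $m$ has type $tm$ for some $t$.

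Divisors of types $tm$ and $t'm$ have intersection number $tt'(d-2)$. If $B(tm)$ has an integral member $C$, then the normal bundle of $C$ is $\omega_C$. Hence
$$\dim B(tm)\le p_a(C)=1+t^2(d-2)/2. \tag{1}$$

The space $M_{\rm Dol}$ is homeomorphic to an affine $d$-fold, so it has no homology above degree $d$. Its projective subvarieties thus have dimension at most $d/2$. So the closed irreducible set $B=h_\beta(M)$ has dimension at least $d/2$.

*Suppose $d>2$.* Consider sums of $l\ge2$ integral curves of types $t_im$, with $\sum t_i=1$. Each $t_i^2(d-2)$ is a positive even integer, so $t_it_k(d-2)\ge2$. By (1), such sums form families of dimension at most
$$d/2+(l-1)-\sum_{i<k}t_it_k(d-2)<d/2.$$
Thus the general member of $B$ is integral, and (1) gives $B=B(m)$, of dimension $d/2$. The general fibre is the compactified Jacobian of an integral locally planar curve, which is connected [AIK].

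*Suppose $d=2$.* Distinct integral curves of types proportional to $m$ are disjoint. A stable sheaf has connected support, so its support cycle is $jC$ with $C$ integral. By (1) and irreducibility, $B=\{b^j:b\in B(m/j)\}$ for a single $j$, and $B(m/j)$ is a line.

This pencil has no base points, so it defines a morphism $Q\to\mathbb P^1$ with smooth general fibre $C$. A local coordinate on $\mathbb P^1$ acts by a scalar on a stable sheaf. Hence the general Hitchin fibre is the moduli space of stable bundles of rank $j$ and fixed degree on $C$. This is connected.

In both cases $B$ is isomorphic to an affine space. Stein factorization shows that all fibres are connected. ∎

As $\varepsilon\to0$, the affine spaces $\varepsilon\cdot B_0$ converge in the affine Grassmannian to a graded linear subspace $A_0$. Choose a graded linear projection $\pi_0$ onto $A_0$. It maps $\varepsilon\cdot B_0$ isomorphically onto $A_0$ for small $\varepsilon$, and hence for all $\varepsilon>0$ by equivariance.

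Thus $A=\{b^j:b\in A_0\}$. Put $\pi(a)=\pi_0(b)^j$, where $b\in\mathbb A_{n/j}$ is the unique polynomial for which $b^j$ and $a$ have the same first $n/j$ coefficients. We also obtain a homeomorphism
$$\overline{\{(\varepsilon\cdot h_\beta(\rho),\varepsilon):\rho\in M(\mathbb C),\ 0<\varepsilon\le1\}}\ \xrightarrow{\ \pi\times\mathrm{id}\ }\ A\times[0,1]. \tag{2}$$
This proves Theorem A(1), except for independence of $\beta$, which is shown in §4.

## 3. Norms and rigidity

### 3.1. Linear algebra

Our non-Archimedean fields contain $\mathbb C$ with its trivial absolute value. Call such a field $K$ **large** if it is algebraically closed and spherically complete, with $|K^*|=\mathbb R_{>0}$. Every valued field has a large extension, and two valued extensions of a field embed over it in a common large field. Write $O_K$, $\mathfrak m$, $\widetilde K$ for the valuation ring, its maximal ideal and its residue field.

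Over a large field, every ultrametric norm on a finite-dimensional space has an orthonormal basis. Any two norms have a common orthogonal basis, and subspaces have orthogonal complements. Norms induce norms on exterior powers and on scalar extensions. See [BE] for these facts. Hadamard's inequality $N(e_1\wedge\dots\wedge e_n)\le\prod N(e_i)$ is an equality exactly for orthogonal bases.

For norms $N,N'$ with common orthogonal basis $(e_i)$, let $\delta(N,N')$ be the list of the numbers $\log\big(N'(e_i)/N(e_i)\big)$ in decreasing order. The sum of its first $r$ entries is the maximum of $\log(N'/N)$ on the $r$-th exterior power. The sum of its last $r$ entries is the minimum.

**Lemma 3.1.** *Suppose $\delta(N_0,N_1)=\mu$, $\delta(N_1,N_2)=\mu'$ and $\delta(N_0,N_2)=\mu+\mu'$. Let $(e_i)$ be orthonormal for $N_0$ and orthogonal for $N_2$, with $\log N_2(e_i)=\mu_i+\mu_i'$. Then $(e_i)$ is orthogonal for $N_1$, and $\log N_1(e_i)=\mu_i$.*

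*Proof.* Put $w=e_1\wedge\dots\wedge e_r$ and $w'=e_r\wedge\dots\wedge e_n$. Comparison with $N_0$ gives $\log N_1(w)\le\mu_1+\dots+\mu_r$. Comparison with $N_2$ gives $\log N_1(w')\le\mu_r+\dots+\mu_n$.

The contraction $\Lambda^r\otimes\Lambda^{n-r+1}\to\Lambda^1\otimes\Lambda^n$ has norm at most one. It sends $w\otimes w'$ to $\pm e_r\otimes(e_1\wedge\dots\wedge e_n)$. Since $\log N_1(e_1\wedge\dots\wedge e_n)=\sum\mu_i$, we get $\log N_1(e_r)\le\mu_r$. Hadamard's inequality now forces equality and orthogonality. ∎

### 3.2. Norms with a given spectral curve

Let $\mathbb A_n^\circ$ consist of those $a\in\mathbb A_n$ for which each $a_j$ has poles of order at most $j-1$. Fix $a\in\mathbb A_n^\circ$. Let $\Delta=\Delta(a)$ be the union of $P$ and the finite set where $a$ has fewer distinct roots than at a general point.

On a simply connected subset of $X\setminus\Delta$, the roots are holomorphic one-forms $\lambda_1,\dots,\lambda_n$. Any two are either identical or nowhere equal, which divides the indices into **blocks**. Choose **phases** $f_i$ with $df_i=\operatorname{Re}\lambda_i$, equal within each block. A **difference** is a function $f_i-f_j$ with $i,j$ in different blocks. Differences are harmonic and have no critical points. An arc is **transverse** if every difference has nowhere vanishing derivative along it.

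Let $\Sigma\supset\Delta$ be finite, and let $V$ be a rank $n$ local system on $X\setminus\Sigma$ over a large field. A family of norms $N_x$ on its stalks is **split** on a set if there is a flat frame $(e_i)$ with
$$N_x\Big(\sum c_ie_i\Big)=\max_i|c_i|\exp f_i(x) \tag{3}$$
throughout that set. The additive constants in the phases can be absorbed in the frame.

An **$a$-norm** is a family that is split near every point of $X\setminus\Sigma$. It is **regular** if $\Sigma=\Delta$. Geometrically, it is an equivariant harmonic map to the building with spectral curve $a$.

At $x\in\Sigma$ we have $\lambda_i=O(|z|^{-1+1/n})\,dz$. Integrating, we see that an $a$-norm converges at $x$ to a norm $N_x$ on the space of nearby multivalued flat sections. The convergence is uniform on sectors of any finite opening. In particular $N_x$ is invariant under the local monodromy.

Call a continuous family of norms $N'$ **admissible** if it has such limits at $\Sigma$, and $\log N'(w)$ is subharmonic for every nonzero local flat section $w$ of every $\Lambda^rV$. Every $a'$-norm is admissible.

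**Proposition 3.2 (rigidity).** *Put $C_x=\{1\}$ for $x\notin P$. Suppose that for each $x\in\Sigma$ the local monodromy of $V$ has characteristic polynomial congruent modulo $\mathfrak m$ to that of $C_x$. If $N$ is an $a$-norm and $N'$ is admissible, then $N'$ is a constant multiple of $N$. If $N'$ is an $a'$-norm, then $a'=a$.*

*Proof.* In a splitting frame for $N$, the sum of the first $r$ entries of $\delta(N_x,N'_x)$ equals
$$\max_{|I|=r}\Big(\log N'_x(e_I)-\sum_{i\in I}f_i(x)\Big),\qquad e_I=\bigwedge_{i\in I}e_i.$$
This function is subharmonic on $X\setminus\Sigma$ and continuous on $X$, so it is constant. Thus $\delta(N_x,N'_x)=(\delta_1,\dots,\delta_n)$ is constant.

Suppose $\delta_r>\delta_{r+1}$. Call a nonzero $w\in\Lambda^rV_x$ *dominant* if
$$\log\big(N'_x(w)/N_x(w)\big)>\delta_1+\dots+\delta_{r-1}+\delta_{r+1}.$$
In an ordered common orthogonal basis, the $e_1\wedge\dots\wedge e_r$ term of a dominant vector is strictly larger for $N'_x$ than all its other terms. So for dominant $w,w'$ there is $c\in K^*$, unique modulo $1+\mathfrak m$, with
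$$N'_x(w'-cw)<N'_x(w').$$
Dominance and this inequality are open conditions on $x$. Dominant local flat sections therefore define a flat bundle on $X\setminus\Sigma$ with abelian structure group $K^*/(1+\mathfrak m)$.

At $x\in\Sigma$, let $\mu$ be the local monodromy of $V$, and take $w$ dominant for the limit norms. The local monodromy $c_x$ of our flat bundle satisfies $N'_x(\mu w-c_xw)<N'_x(w)$. Hence $|c_x|=1$, and its reduction is an eigenvalue of the reduction of $\Lambda^r\mu$. So it is a product of $r$ eigenvalues of $C_x$. But $\prod_xc_x=1$ in $K^*/(1+\mathfrak m)$, contradicting genericity.

Thus all the $\delta_i$ agree, and $N'$ is a constant multiple of $N$. Finally, for nearby $x,y$ the list $\delta(N_x,N_y)$ consists of the numbers $f_i(y)-f_i(x)$. So $N$ determines the polynomial $\prod_i(t-\operatorname{Re}\lambda_i(\zeta))$ in $t$ and the tangent vector $\zeta$. By unique factorization it determines $a$. ∎

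A point $\nu\in M^{\rm an}$ defines a local system $V_\nu$ over any large extension of its completed residue field. By Proposition 3.2 and passage to a common extension, there is at most one $a$ for which $V_\nu$ has an $a$-norm over some such field.

## 4. Limits of harmonic maps

Here $\beta$ is arbitrary and $h=h_\beta$. Write locally $\varphi=\psi\,dz$. Simpson's estimate [Mo, Proposition 2.1] says that if the eigenvalues of $\psi$ are bounded by $\Lambda$ on a disc, then $|\psi|\le C(1+\Lambda)$ on a smaller disc. The constant depends only on $n$ and the discs.

Thus $|\psi|\le C(1+\|h(\rho)\|)$ locally on $U$. This bounds parallel transport along any fixed path, and gives
$$\log|f(\rho)|\le C_f\big(1+\|h(\rho)\|\big)\qquad(f\in\mathbb C[M]). \tag{4}$$

**Proposition 4.1.** *Let $\omega$ be an ultrafilter on $M(\mathbb C)\times(0,1]$ along which $\varepsilon\to0$ and $\varepsilon\cdot h(\rho)\to a$. Then $a\in\mathbb A_n^\circ$, the ultrafilter converges to a point $\nu\in M^{\rm an}$, and $V_\nu$ has a regular $a$-norm over some large field.*

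*Proof.* The residue eigenvalues are fixed and $\varepsilon\to0$, so $a\in\mathbb A_n^\circ$. All limits below are along $\omega$.

*Step 1: the limit norms.* Take the families of complex numbers $c$ with $\lim|c|^\varepsilon<\infty$, modulo those with limit zero. They form a non-Archimedean field. Apply the same construction to vectors in the stalks of the local systems, measured by the harmonic metrics.

Since $u=\varepsilon\psi$ is locally bounded, we get a local system on $U$ with a locally Lipschitz family of norms $N_x$. Orthonormal bases give orthonormal bases in the limit. Writing the monodromy in such a basis identifies the local system with $V_\nu$, where $|f|_\nu=\lim|f(\rho)|^\varepsilon$.

By singular value decomposition, $\delta(N_x,N_y)$ is the limit of $\varepsilon$ times the logarithms of the singular values of parallel transport. We now extend scalars to a large field.

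*Step 2: transverse segments.* We claim that for a transverse straight segment from $x$ to $y$ in a coordinate disc,
$$\delta(N_x,N_y)=\text{the decreasing rearrangement of }\big(f_i(y)-f_i(x)\big)_i. \tag{5}$$
Hitchin's equation gives the Bochner identity
$$\partial_z\partial_{\bar z}|u|^2=|\nabla_zu|^2+\tfrac14\varepsilon^{-2}\big|[u,u^*]\big|^2.$$
Integrating against a cutoff function shows that the right side has locally bounded integral.

Fix a small $\tau>0$. By Fubini, for each $(\rho,\varepsilon)$ we can choose a parallel translate of the segment, at distance at most $\tau$, on which the right side has integral at most $C/\tau$. These translates converge to a transverse segment $\gamma$.

In $\nabla$-parallel unitary frames along the translates, the matrices $u$ are uniformly bounded and uniformly $\frac12$-Hölder. They therefore converge uniformly. The limit is normal, because $[u,u^*]\to0$ in $L^2$. Its eigenvalues are the $\lambda_i/dz$ along $\gamma$.

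Let $\zeta$ be the velocity of the segments. Flat sections satisfy
$$s'=\varepsilon^{-1}bs,\qquad b=\tfrac12(\zeta u+\bar\zeta u^*).$$
The Hermitian matrices $b$ converge uniformly to a matrix with eigenvalues $\operatorname{Re}\lambda_i(\zeta)$.

Pass to the $r$-th exterior power. The top eigenvalue $\sigma(t)$ of the limit is the sum of the $r$ largest numbers $\operatorname{Re}\lambda_i(\zeta)$. By transversality it has constant multiplicity, and it exceeds any other eigenvalue by at least some $c>0$. The transport $\Phi$ on this exterior power clearly satisfies $\lim\varepsilon\log\|\Phi\|\le\int\sigma$.

For the reverse inequality fix $0<\eta<c/4$. Choose a continuous unitary frame adapted to the top eigenspace, and approximate it by a smooth unitary frame. In this frame the equation eventually reads
$$\varepsilon s'=\big(\operatorname{diag}(\sigma I,b_-)+\mathcal E\big)s,\qquad b_-\le\sigma-c,\quad\|\mathcal E\|\le\eta.$$
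Write $s=(s_+,s_-)$. Where $|s_-|\le|s_+|$ we have $\varepsilon(\log|s_+|)'\ge\sigma-2\eta$. Where $|s_-|=|s_+|$ we also have $\varepsilon(\log|s_-|)'\le\sigma-c+2\eta$. So the cone $|s_-|\le|s_+|$ is invariant, and $\lim\varepsilon\log\|\Phi\|\ge\int(\sigma-2\eta)$.

Letting $\eta\to0$ proves (5) for $\gamma$. The Lipschitz bound and $\tau\to0$ give (5) for the original segment.

*Step 3: splitting.* Let $x\notin\Delta$ be the midpoint of a short transverse segment $[x_-,x_+]$. For $y$ near $x$, the segments $[x_-,y]$ and $[y,x_+]$ are transverse and order the phase increments in the same way. By (5), Lemma 3.1 applies to $N_{x_-},N_y,N_{x_+}$. A common orthogonal basis of $N_{x_-}$ and $N_{x_+}$ therefore splits $N$ near $x$. ∎

**Proposition 4.2.** *The continuous proper extension $H_\beta$ exists. For $\nu\in M^{\rm an}$, the value $H(\nu)$ is the unique $a$ for which $V_\nu$ has an $a$-norm over some large field, and this norm can be taken regular. Moreover:*

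1. *$H(\nu^t)=t\cdot H(\nu)$ for $t>0$;*
2. *$H(\nu)=0$ if and only if $|f|_\nu\le1$ for all $f\in\mathbb C[M]$;*
3. *$H(M^{\rm an})=A$, and each fibre $Z_a=H^{-1}(a)\subset M^{\rm an}$ is connected.*

*Proof.* First suppose $|f|_\nu\le1$ for all $f$. Then $\nu$ gives an $O_K$-point of $M$ for a large field $K$. It lifts to $R(O_K)$, since $R\to M$ is smooth and surjective. Thus $V_\nu$ has a parallel norm, which is a $0$-norm.

Now let $\nu$ be arbitrary, and let $\omega$ be an ultrafilter on the Archimedean part converging to $\nu$. Suppose $\varepsilon\|h(\rho)\|\to\infty$, and replace $\varepsilon$ by $\varepsilon'=1/\|h(\rho)\|$. Proposition 4.1 gives a limit $\nu'$ with an $a'$-norm, where $\|a'\|=1$. But $\varepsilon'/\varepsilon\to0$, so $|f|_{\nu'}\le1$ for all $f$. Hence $V_{\nu'}$ also has a $0$-norm, contradicting rigidity.

So $\varepsilon\cdot h(\rho)$ has a finite limit $a$, and $V_\nu$ has a regular $a$-norm. By rigidity, $a$ depends on neither $\omega$ nor $\beta$. A map from a dense subset to a metric space which has a limit at every point extends continuously. This gives $H_\beta$.

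By (4) and density, $\log|f|\le C_f(\varepsilon+\|H_\beta\|)$ on $M^{\rm hyb}$, where $\varepsilon=0$ on $M^{\rm an}$. This gives properness and completes statement 2. Replacing $\varepsilon$ by $t\varepsilon$ gives statement 1.

By properness and density, $H(M^{\rm an})$ is the asymptotic cone of $h_\beta(M)$ for every $\beta$. This completes the proof of Theorem A(1).

For connectedness take $\beta$ general. Using (2), regard $(H_\beta,\varepsilon)$ as a proper map $M^{\rm hyb}\to A\times[0,1]$. Over $A\times(0,1]$ it is surjective with connected fibres, by Proposition 2.1. Let $A_i$ be closed balls in $A\cong\mathbb C^{d/2}$ shrinking to $a$. The preimage of $A_i\times(0,1/i]$ is connected, so its closure is compact and connected. By density, the decreasing intersection of these closures is $Z_a$. Hence $Z_a$ is connected. ∎

## 5. A cell decomposition determined by the spectral curve

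Fix $a\in\mathbb A_n^\circ$. For a nonempty set $\Omega$ carrying bounded phases, put
$$\mathfrak g(\Omega)=\{g\in\operatorname{Mat}_n(K):|g_{ij}|\exp(f_i-f_j)\le1\text{ on }\Omega\text{ for all }i,j\}.$$
This ring is a free $O_K$-module of rank $n^2$. Its unit group $G(\Omega)$ consists of the matrices preserving the norms (3) throughout $\Omega$. Two splitting frames on $\Omega$ differ by an element of $G(\Omega)$.

**Lemma 5.1 (gluing).** *Let $\Omega_1,\Omega_2$ be compact subsets of a simply connected open subset of $X\setminus\Delta$, and suppose $\Omega_0=\Omega_1\cap\Omega_2$ has nonempty interior. Suppose that for each difference $f$, the number $\max_{\Omega_0}f$ equals $\max_{\Omega_1}f$ or $\max_{\Omega_2}f$. Then a family split on $\Omega_1$ and on $\Omega_2$ is split on their union.*

*Proof.* It suffices to show $G(\Omega_0)=G(\Omega_1)G(\Omega_2)$. We use successive approximation, as in Cartan's matrix lemma.

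Let $J\subset\mathfrak g(\Omega_0)$ be the two-sided ideal generated by the off-diagonal blocks. At an interior point $x_0$ of $\Omega_0$, each difference is strictly below its maximum. So there is $\theta<1$, depending only on $x_0$ and $\Omega_0$, such that elements of $J^k$ have operator norm at most $\theta^k$ at $x_0$.

A unit is therefore the product of its block diagonal part and an element of $1+J$. The block diagonal part is a unit, and it lies in every $G(\Omega)$.

Each $J^k$ is the sum of its blocks. By hypothesis, each block lies in $\mathfrak g(\Omega_1)$ or in $\mathfrak g(\Omega_2)$. So any $g\in1+J^k$ can be written $1+y_1+y_2$ with $y_i\in J^k\cap\mathfrak g(\Omega_i)$. The geometric series shows that $1+y_i\in G(\Omega_i)$, and
$$(1+y_1)^{-1}g\,(1+y_2)^{-1}\in1+J^{2k}.$$
Iterating gives convergent products and the required factorization. ∎

**Lemma 5.2.** *Let $\Pi\subset X\setminus\Delta$ be an embedded rectangle with coordinates $(s,t)\in[0,1]^2$. Suppose each difference is monotone in $s$, in the same sense for all $t$, and is monotone in $t$ on each side $s=0$ and $s=1$. Then every regular $a$-norm is split on $\Pi$.*

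*Proof.* The norm is split on all sufficiently small subrectangles. Glue overlapping ones successively in the $s$-direction. Monotonicity in $s$ gives the hypothesis of Lemma 5.1. So the norm is split on all sufficiently thin strips $[0,1]\times[t,t']$.

For each difference $f$, the function $\max_sf(s,t)$ is $f(0,t)$ or $f(1,t)$, so it is monotone in $t$. Lemma 5.1 therefore glues overlapping strips as well. ∎

**Lemma 5.3.** *Let $T$ be a coordinate triangle meeting $\Delta$ only in its apex $p$. Suppose that the two sides through $p$ are transverse away from $p$, and that all segments in $T$ parallel to the base are transverse. Then every regular $a$-norm is split on $T\setminus\{p\}$.*

*Proof.* Exhaust $T\setminus\{p\}$ by trapezoids $T_1\subset T_2\subset\cdots$, cutting parallel to the base. Lemma 5.2 gives a splitting frame $(e_i^k)$ on each $T_k$.

Fix $x_0$ in the interior of $T_1$, with $\theta<1$ as in the proof of Lemma 5.1. Multiply each frame by a block diagonal unit, so that its transition matrix to $(e_i^1)$ lies in $1+J$. Then $e_i^k$ belongs to
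$$B_i^k=\{v:\ N_x(v)\le\exp f_i(x)\text{ on }T_k,\quad N_{x_0}(v-e_i^1)\le\theta\exp f_i(x_0)\}.$$
For fixed $i$, these sets are decreasing cosets of lattices. Spherical completeness, applied to one coordinate at a time, gives a vector $v_i$ in all of them.

The second condition shows that $\log N_x(v_1\wedge\dots\wedge v_n)-\sum f_i(x)$ vanishes at $x_0$. This function is locally constant, so it vanishes everywhere. The first condition and Hadamard's inequality now show that $(v_i)$ is a splitting frame. ∎

**Proposition 5.4.** *There is a finite connected graph $\Gamma\subset X$, depending only on $a$, whose vertex set contains $\Delta$ and whose faces are open discs, such that:*

1. *Every edge is transverse, except at endpoints in $\Delta$.*
2. *Suppose a difference $f$ decreases away from a vertex $x$ along both edges of a corner at $x$. Then $f<f(x)$ at all points other than $x$ of the closed corner near $x$.*
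3. *Every regular $a$-norm, over every large field, is split on every face.*

*Proof.* *Near $\Delta$.* Take a coordinate $z$ at $p\in\Delta$. By Puiseux expansion, each difference satisfies
$$df=\operatorname{Re}\big(cz^{\mu-1}(1+o(1))\,dz\big),\qquad c\ne0,\ \mu>0.$$
So all but finitely many rays from $p$ are transverse near $p$. Also, for any ray, all but finitely many constant directions are transverse throughout some small thin sector around it.

By compactness of the circle, we can choose finitely many short transverse radial segments such that each sector between consecutive ones has, near $p$, a transverse direction parallel to none of its rays. Cutting in these directions gives triangles as in Lemma 5.3. Take them so small that the radial segments extend beyond them.

The triangles form closed star-shaped neighbourhoods of the points of $\Delta$. Let $X'$ be the complement of the interiors of these neighbourhoods.

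*Away from $\Delta$.* Fix a metric on $X$. By compactness there is $\ell>0$ such that through each $x\in X'$ passes a transverse coordinate segment, both halves of which leave the $\ell$-ball about $x$. Cover $X'$ by the interiors of finitely many coordinate parallelograms $\Pi\subset X\setminus\Delta$ of diameter less than $\ell$. Choose them so that both side directions are transverse throughout $\Pi$.

Let $\Gamma_0$ be the union of the radial segments, the bases of the triangles and the sets $\partial\Pi\cap X'$. Add finitely many transverse segments in $X'$ to make it connected. All these arcs are real analytic, so $\Gamma_0$ is a finite graph.

Call a point of a graph *good* if it is interior to a transverse arc contained in the graph. Outside $\Delta$, only finitely many points of $\Gamma_0$ are not good, and they lie in the interior of $X'$.

For each such point $x$, choose $\Pi$ containing $x$ in its interior. Add a transverse segment through $x$, stopping in each direction when it first meets $\partial\Pi\cup\partial X'$. Its endpoints lie on $\Gamma_0$. In the resulting graph $\Gamma$, every point outside $\Delta$ is therefore good.

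*Verification.* Property 1 holds by construction. Each face is the interior of a triangle or lies in a parallelogram. So property 3 follows from Lemmas 5.2 and 5.3. The faces are discs because $\Gamma$ is connected and is not contained in a parallelogram.

At a point of $\Delta$, property 2 holds because $f$ is monotone on segments parallel to the base of the triangle. At another vertex $x$, the set $\{f\ge f(x)\}\setminus\{x\}$ is locally a punctured half-disc. It is connected and misses the two edges of the corner. Since $x$ is good, it contains the germ of another edge. Hence it misses the corner. ∎

## 6. Good reduction and the proof of Theorem B

Fix $a\in A$, a large field $K$, and a graph $\Gamma$ as in Proposition 5.4, with vertex set $\Sigma$.

### 6.1. The scheme of gluing data

On each face $F$ choose phases. Formula (3) then defines *model norms* on $K^n$, which extend continuously to the boundary of $F$. We regard each $G(\Omega)$ as a smooth affine group scheme over $O_K$: it is the open subscheme of the affine space $\mathfrak g(\Omega)$ where the determinant is invertible.

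Orient each edge $E$. Let $\mathcal W_E$ parametrize the matrices that carry the model norms on its right isometrically to those on its left, all along $E$. The two systems of phases differ by a permutation and constants. So $\mathcal W_E$ is a translate of $G(E)$ by a monomial matrix, and $\mathcal W=\prod_E\mathcal W_E$ is smooth and affine over $O_K$.

Let $L\supset K$ be large. A point $g\in\mathcal W(O_L)$ glues the trivial local systems on the faces to a local system $V_g$ on $X\setminus\Sigma$, with a family of norms $N_g$.

This family is an $a$-norm. Indeed, differences are strictly monotone along $E$. So at an interior point of $E$ the off-block inequalities defining $\mathfrak g(E)$ are strict, and they persist nearby. This applies to each element of $G(E)$ and to its inverse, so a splitting frame extends across the edge.

Each corner $c$ at a vertex $x$ has a lattice $\Lambda_c$, the unit ball of its model norm at $x$. The matrices $g_E$ identify the lattices of adjacent corners. Going once around $x$ from a chosen corner gives the local monodromy, as a morphism of $O_K$-schemes
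$$\mu_x:\mathcal W\to GL(\Lambda_c)\cong GL_n.$$
Each edge contributes inverse factors at its two ends. So $\mu=(\mu_x)$ takes values in the smooth scheme
$$\mathcal T=\Big\{(\mu_x)\in GL_n^\Sigma:\prod_x\det\mu_x=1\Big\}.$$
Put $C_x=\{1\}$ for $x\notin P$. Semisimple classes are closed, so $\mathcal C=\prod_x(C_x)_{O_K}$ is a smooth closed subscheme of $\mathcal T$. Define
$$\mathcal Y=\mu^{-1}(\mathcal C).$$

**Proposition 6.1.** *The scheme $\mathcal Y$ is smooth over $O_K$ along its special fibre.*

*Proof.* Let $y\in\mathcal Y(\widetilde K)$. By the Jacobian criterion, it suffices to show that on the special fibre $\mu:\mathcal W\to\mathcal T$ is transverse to $\mathcal C$ at $y$.

Use right translation and the trace pairing to write a covector on $GL_n^\Sigma$ as a tuple $s=(s_x)$ of matrices over $\widetilde K$. Suppose that $s$ annihilates $T\mathcal C$ and the image of $d\mu$. We must show that all $s_x$ equal one scalar, since such tuples form the annihilator of $T\mathcal T$.

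*Step 1: the linear conditions.* Annihilating $T\mathcal C$ means that $s_x$ commutes with $\mu_x(y)$. Transporting $s_x$ around $x$ thus gives a well-defined $s_c\in\operatorname{End}(\Lambda_c/\mathfrak m\Lambda_c)$ at each corner. Write $s_c$ in a basis obtained by rescaling the standard basis, with the same factor within each block.

Let $E$ be a side of a face, joining its corners $c$ at $x$ and $c'$ at $x'$. Varying the gluing along $E$ by $\chi\in\mathfrak g(E)$ gives
$$\operatorname{tr}(s_c\chi_c)=\operatorname{tr}(s_{c'}\chi_{c'}), \tag{6}$$
where $\chi_c,\chi_{c'}$ are the reductions of $\chi$ on the two lattices.

Taking $\chi$ block diagonal shows that $s_c$ and $s_{c'}$ have the same block diagonal part. So each face $F$ has one block diagonal matrix $s_F$ common to all its corners.

Next suppose that a difference $f_j-f_i$ decreases from $x$ to $x'$. Let $\chi$ have a single nonzero entry, in position $(j,i)$, of the largest allowed size. Then $\chi_c\ne0$ and $\chi_{c'}=0$, so (6) gives $(s_c)_{ij}=0$. Consequently:

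$(*)$ If an off-block entry $(s_c)_{ij}$ is nonzero, then $f_i-f_j$ decreases away from $x$ along both edges of $c$.

*Step 2: an approximately flat endomorphism.* Suppose that some $s_{x_0}$ is not scalar. Subtract one of its eigenvalues from every $s_x$. Then $s_{x_0}$ is nonzero and not invertible.

Lift $y$ to $g\in\mathcal W(O_K)$, and put $V=V_g$ and $N=N_g$. These satisfy the hypotheses of Proposition 3.2. Lift each $s_F$ to a block diagonal matrix $\tilde s_F$ over $O_K$, viewed as a flat endomorphism of $V$ on $F$. Lift each $s_x$ to an endomorphism $\tilde s_x$ of its lattice, viewed as a multivalued flat endomorphism near $x$.

These lifts agree up to errors of operator norm less than one, as follows.

- Consecutive determinations of $\tilde s_x$ differ by norm less than one at $x$, because $s_x$ commutes with $\mu_x(y)$. By continuity this also holds near $x$.
- In a closed corner of $F$ at $x$, we have $\|\tilde s_x-\tilde s_F\|<1$ at all points near $x$ other than $x$. Entries with zero reduction stay small by continuity. The other entries are off-block, and they become small by $(*)$ and Proposition 5.4(2).
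- Along the interior of an edge between $F$ and $F'$, we have $\|\tilde s_F-\tilde s_{F'}\|<1$. The off-block entries are small by strict monotonicity. The norm of the block diagonal part is constant along the edge, and it is less than one near a vertex by the previous item.

*Step 3: a second norm.* Cut $X$ into small discs around the vertices, each slit along an edge, and the remaining parts of the faces. Let $\tilde s$ be $\tilde s_x$ on the discs and $\tilde s_F$ on the other pieces. The cuts form a compact set, so all jumps of $\tilde s$ have norm less than some $\theta<1$. Define
$$N'(v)=\max\{\theta N(v),\,N(\tilde sv)\}.$$
By the ultrametric inequality, the formulas from the two sides of a cut agree in a neighbourhood of it.

Locally, $N'$ is the restriction of a split norm on $V\oplus V$ along the flat embedding $v\mapsto(v,\tilde sv)$. The same holds for its exterior powers. So $\log N'(w)$ is locally a maximum of finitely many harmonic functions. The limits at the vertices exist, and hence $N'$ is admissible.

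By Proposition 3.2, $N'$ is proportional to $N$. But at $x_0$ we have $N'=N$ on a unit vector whose reduction is not killed by $s_{x_0}$, and $N'<N$ on a unit vector whose reduction is killed. This is a contradiction.

So every $s_x$ is scalar. The scalars agree by (6) and the connectedness of $\Gamma$. ∎

### 6.2. Contractibility

Let $Y$ be the Berkovich generic fibre of the formal completion of $\mathcal Y$. It is compact, and its points are represented by elements of $\mathcal Y(O_L)$ for large $L\supset K$.

Berkovich proved that the generic fibre of a smooth formal scheme over $O_K$ deformation retracts onto a discrete set, with one point for each component of the special fibre. This is the smooth case of the skeleton theorem in [Be, §5]. By Proposition 6.1, every connected component of $Y$ is therefore contractible.

The construction $g\mapsto V_g$ is algebraic, and it gives a continuous map $q:Y\to M_K^{\rm an}$. Let $\mathrm{pr}:M_K^{\rm an}\to M^{\rm an}$ be the projection.

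**The image of $q$ is $\mathrm{pr}^{-1}(Z_a)$.** Each $V_g$ has an $a$-norm, which gives one inclusion by Proposition 4.2. Conversely, the local system of a point of $\mathrm{pr}^{-1}(Z_a)$ has a regular $a$-norm over some large $L\supset K$. By Proposition 5.4(3) we can choose splitting frames on all faces. Their transition matrices form a point of $\mathcal W(O_L)$. Its local monodromies lie in $GL_n(O_L)\cap C_x(L)=C_x(O_L)$, so it is a point of $\mathcal Y(O_L)$.

**The fibres of $q$ are orbits.** The group scheme $\mathcal G=\prod_FG(F)$ acts on $\mathcal Y$ by changing frames, and this preserves $q$. Two points with the same image give isomorphic local systems over a common large field $L$. By rigidity their $a$-norms are proportional. After multiplying by a scalar, the isomorphism is an isometry. So the two points differ by an element of $\mathcal G(O_L)$.

**The map $q$ has a continuous section over its image.** For $y\in Y$, let $\tau(y)$ be its translate by the Gauss point of $\mathcal G$. Explicitly, let $f$ be a regular function on $\mathcal Y_K$. Write $f(\gamma\cdot y)$ as a polynomial in integral coordinates of $\gamma\in\prod_F\mathfrak g(F)$, divided by a power of $\prod_F\det\gamma_F$. Then $|f|_{\tau(y)}$ is the maximum of the absolute values at $y$ of the coefficients of that polynomial.

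This formula shows that $\tau$ is continuous, and $q\circ\tau=q$. Since residue fields are infinite, $|f|_{\tau(y)}$ is also the maximum of $|f|$ on the orbit of $y$, that is, on the fibre of $q$ through $y$. So $\tau$ is constant on fibres. A continuous surjection of compact Hausdorff spaces is a quotient map, so $\tau$ descends to the required section.

**The map $\mathrm{pr}$ has a continuous section.** Write a function on $M_K$ as $\sum f_i\otimes b_i$, with the $b_i\in K$ orthogonal over $\mathbb C$. Send $\nu$ to the tensor product seminorm $\max_i|f_i|_\nu|b_i|$. This is multiplicative because $\mathbb C$ is algebraically closed [Po, §3], and it is continuous in $\nu$.

Composing the two sections exhibits $Z_a$ as a retract of $Y$. By Proposition 4.2, $Z_a$ is nonempty and connected. It is therefore a retract of one component of $Y$, and so it is contractible. Together with Proposition 4.2, this proves Theorem B. ∎

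## 7. Proof of Theorem A(2)

Identify $S$ with $\{a\in A:\|a\|=1\}$, and let $\mathcal L=H^{-1}(S)\subset M^{\rm an}$. This space is compact. By Proposition 4.2, the set of points of $M^{\rm an}$ whose centre on $\overline M$ lies in the boundary is
$$M^{\rm an}\setminus Z_0\cong\mathcal L\times\mathbb R_{>0}.$$

Put $\nu(D_i)=-\log|z_i|_\nu$, where $z_i$ is a local equation of $D_i$ at the centre of $\nu$. Thuillier [T] proved that the map $M^{\rm an}\setminus Z_0\to\mathbb D$ with barycentric coordinates proportional to the $\nu(D_i)$ is a homotopy equivalence. So its restriction $\mathrm{trop}:\mathcal L\to\mathbb D$ is one as well. Choose $\kappa:\mathbb D\to S$ with
$$\kappa\circ\mathrm{trop}\simeq H|_{\mathcal L}.$$

**The map $\kappa$ is a homotopy equivalence.** By Theorem B and the Vietoris–Begle theorem, $H|_{\mathcal L}$ is an isomorphism on integral Čech cohomology. Thus $\kappa$ is an integral cohomology isomorphism of finite complexes, and hence a homology isomorphism. If $d=2$, then $\mathbb D$ is a graph and this suffices.

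Let $d\ge4$. Pull the universal cover of $\mathbb D$ back to a principal $\pi_1(\mathbb D)$-bundle on $\mathcal L$. It has a section over each fibre of $H$, since the fibre is contractible. By compactness, this section extends over the preimage of an open subset of $S$.

The resulting transition functions are locally constant, hence constant on fibres, and so they descend to $S$. Since $S$ is simply connected, the bundle is trivial. Therefore $\mathbb D$ is simply connected, and Whitehead's theorem applies.

**The two maps at infinity agree.** Let $s_i$ be the canonical section of $\mathcal O(D_i)$, and choose smooth Hermitian metrics. For large $c$, the functions
$$\ell_i=\max(0,-\log|s_i|-c)$$
are supported in small neighbourhoods of the $D_i$. We may use $\ell_i/\sum_k\ell_k$ to define $\mathrm{ev}$.

The function $\varepsilon\ell_i(\rho)$ extends continuously to $M^{\rm hyb}$, with value $\nu(D_i)$ at $\nu$. To see this, take an ultrafilter converging to $\nu$. The points $\rho$ converge in $\overline M(\mathbb C)$. Choose an affine neighbourhood of their limit on which $D_i$ has an equation $z_i$. Its regular functions are bounded along the ultrafilter, so it contains the centre of $\nu$. Finally $\ell_i=-\log|z_i|+O(1)$ along the ultrafilter.

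Now consider the compact space $\mathcal N=\{\|H_\beta\|=1\}\subset M^{\rm hyb}$. Via $\varepsilon=1/\|h_\beta(\rho)\|$, we have
$$\mathcal N=\mathcal L\sqcup\{\rho\in M(\mathbb C):\|h_\beta(\rho)\|\ge1\}.$$
Near $\mathcal L$, the map $\mathrm{ev}$ extends continuously by $\mathrm{trop}$, and $[\pi\circ h_\beta]$ extends continuously by $H$. Thus the extensions of $\kappa\circ\mathrm{ev}$ and $[\pi\circ h_\beta]$ are homotopic on $\mathcal L$.

The sphere is a neighbourhood retract of Euclidean space. By Tietze's theorem, the two maps are therefore homotopic on a neighbourhood of $\mathcal L$ in $\mathcal N$. By compactness, this neighbourhood contains all $\rho$ with $\|h_\beta(\rho)\|$ sufficiently large. Since $h_\beta$ is proper, this proves Theorem A. ∎
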